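\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}\newcommand{\vp}{\varphi}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\nn}{\mathbf n}\newcommand{\xx}{\mathbf x}\newcommand{\hO}{\widehat\Omega}
\newcommand{\Rea}{\operatorname{Re}}\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{\bf Time-periodic and quasi-periodic vortex patches\\ near the Rankine vortex}
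\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Euler equations in the whole plane have simply connected vortex patches, arbitrarily close to the disc, which are periodic in time and do not move rigidly. We also obtain patches which are quasi-periodic with two frequencies. The boundaries are real analytic and the order of rotational symmetry can be any $m\ge1$. The disc is completely resonant, and no external parameter is used. We do not treat more than two frequencies.
\end{abstract}

\section{Introduction}

The vorticity $\varpi$ of an ideal incompressible fluid filling the plane $\C$ obeys
\begin{equation}\label{euler}
\partial_t\varpi+v\cdot\nabla\varpi=0,\qquad v=\nabla^\perp\psi,\qquad
\psi=\frac1{2\pi}\log|\cdot|*\varpi .
\end{equation}
If $\varpi$ is initially the characteristic function of a bounded domain, then the unique Yudovich solution is at each time the characteristic function of a domain $D_t$, called a vortex patch. See \cite[Chapter 8]{MB}. The unit disc is a stationary patch, the Rankine vortex. Patches which rotate rigidly are called V-states. Kirchhoff's ellipses are V-states, and so are the $m$-fold symmetric patches computed by Deem and Zabusky \cite{DZ} and obtained by Burbea \cite{B} by bifurcation from the disc (see also \cite{HMV}).

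The equation linearized at the disc has the solutions
\[
r=1+\e\sum_j U_j\cos\Big(j\theta-\frac{j-1}2\,t\Big),
\]
written in polar coordinates. A single mode continues to a V-state. The problem we address is whether a superposition of several modes, which changes shape as it moves, can be continued to an exact solution. All the frequencies $(j-1)/2$ are commensurable, and the equation contains no parameter with which to move them.

The known KAM constructions avoid this complete resonance by changing either the equation or the equilibrium. Quasi-periodic patches near the disc exist for the generalized SQG, the quasi-geostrophic shallow-water and the Euler-$\alpha$ equations \cite{HHM1,HR,R}, and for the Euler equations inside a circular wall \cite{HaR}. In each case a parameter of the problem has to lie in a Cantor set. For \eqref{euler}, Berti, Hassainia and Masmoudi \cite{BHM} found quasi-periodic patches, with any number of frequencies, near Kirchhoff ellipses. Hassainia, Hmidi and Roulley \cite{HHR1} found them near annuli. The aspect ratio in \cite{BHM} ranges over a compact subset of $(1,\infty)$. It may be close to $1$, but the oscillation is then small compared with the eccentricity. The solutions of \cite{BHM} with one frequency are periodic in a rotating frame, whose angular velocity is not shown to be commensurable with that frequency. Other non-rigid motions, periodic in a fixed or in a moving frame, have been constructed with several patches \cite{HHM2,FHM} or in bounded domains \cite{HHR2}. We refer to \cite{G} for a survey.

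To our knowledge, no non-rigid invariant tori of \eqref{euler} were known to issue from the disc itself. Nor was a single simply connected patch in the plane known to be periodic in time without being a V-state. Our main result provides both.

\begin{thA}
For every $m\ge1$ there exist simply connected $m$-fold symmetric vortex patches, with real analytic boundary and as close to the unit disc as we wish in any $C^k$ norm, which are periodic in time and do not move rigidly. There also exist such patches which are quasi-periodic with two frequencies and are not periodic.
\end{thA}

The proof has two halves. In the first we write the boundary by conformal mapping and solve the equation to a high order in the amplitude. The first obstruction is the traveling wave equation for the filamentation equation of Dritschel \cite{D}; see Biello and Hunter \cite{BH}, and Constantin, Dritschel and Germain \cite{CDG}, whose Fourier form of the equation we recover. We solve it by bifurcation from a single mode. Such bifurcations were studied recently by Cacchi\`o \cite{C}. We need in addition a non-degeneracy property involving the motion of the boundary particles, so we give a complete proof. High order approximation was used against a complete resonance in \cite{IPT}, for standing water waves.

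In the second half we correct the approximation by Newton's method with an approximate inverse, as in \cite{Z}. We parametrize the boundary so that fluid particles move with constant speed in the parameter. The linearized operator is then triangular in the frame of the curve, as in the parametrization method of \cite{LGJV}. Its normal part is a Fourier multiplier plus a smoothing operator, a structure already exploited in \cite{BHM}. As in \cite{HHM2}, the small divisors cost derivatives only in the space variable. This allows us to invert the smoothing part with the first half of the proof, and no reducibility argument is needed.

Here is the detailed statement.

\begin{thB}
Let $m\ge1$ and $n=\max(m,2)$. There are a closed square $\Xi\subset\R\times(0,\infty)$, a real function $\nu$ and a real analytic profile
\[
U(\theta)=\sum_{j=n,\,n+m,\,n+2m,\dots}U_je^{ij\theta},\qquad U_j\in\R,\qquad U_nU_{n+m}\ne0,
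\]
both depending smoothly on $\xi=(\lambda,\rho)\in\Xi$, with the following properties.
\begin{enumerate}
\item For each small $\e>0$ there is a set $\Xi_\e\subset\Xi$ with $|\Xi\setminus\Xi_\e|\le C\e$ such that, for each $\xi\in\Xi_\e$, equation \eqref{euler} has an $m$-fold symmetric patch solution with real analytic boundary
\[
D_t=e^{i\Omega t}\{re^{i\theta}:r<R(\omega t,\theta)\},\qquad
\omega=\tfrac12+\e^2\lambda,\qquad \Omega=\tfrac12+\e^2\nu+O(\e^3).
\]
The function $R$ is defined on $\T^2$ and, in every $C^k$ norm in $\theta$,
\begin{equation}\label{shape}
R(\vp,\theta)=1+\e\sum_jU_j\cos(\vp+j\theta)+O(\e^2).
\end{equation}
The boundary particles have mean angular velocity $\Omega+\e^2\rho$.
\item The motion is not rigid. It is periodic if and only if $\Omega/\omega$ is rational.
\item There is $\gamma_0>1$ such that each $\gamma\in(1,\gamma_0)$ equals $\Omega/\omega$ for uncountably many different solutions as above, with $\e$ a fixed multiple of $\sqrt{\gamma-1}$.
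\end{enumerate}
\end{thB}

Theorem A follows by taking $\gamma$ rational or irrational. Notice that $U$ does not depend on $\e$. Thus the change of shape is of the same order as the distance to the disc.

Throughout, $m$ is fixed and constants may depend on $m$ and $\Xi$, but not on $\e$.

\section{The equation of a modulated patch}

Let $z(s)$, $s\in\T=\R/2\pi\Z$, be a smooth positively oriented Jordan curve, and set
\[
\cK[z]b(s)=\frac1{2\pi}\int_\T\log|z(s)-z(s')|\,b(s')\,ds' .
\]
The velocity of the enclosed patch at $z(s)$ is $-\cK[z]z_s$ \cite[Chapter 8]{MB}. We look for motions of the boundary particles of the form
\[
Z(t,s)=e^{i\Omega t}z(\omega t,s+\mu t),\qquad z=z(\vp,s):\T^2\to\C .
\]
They define a patch solution of \eqref{euler} provided
\begin{equation}\label{F}
F(z,\Omega):=\cD z+i\Omega z+\cK[z]z_s=0,\qquad \cD=\omega\partial_\vp+\mu\partial_s .
\end{equation}
The unknowns are $z$ and $\Omega$. The other two frequencies are prescribed:
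\[
\omega=\tfrac12+\e^2\lambda,\qquad \mu=\e^2\rho .
\]

\subsection{The Banach spaces}

For $f=\sum f_{\ell j}e^{i(\ell\vp+js)}$ and $\sigma\ge0$ put
\[
\|f\|_{Y_\sigma}=\sum|f_{\ell j}|e^{\sigma|j|},\qquad
\|f\|_{X_\sigma}=\sum(1+|\ell|)(1+|j|)|f_{\ell j}|e^{\sigma|j|}.
\]
Both $X_\sigma$ and $Y_\sigma$ are Banach algebras, and $\|f_s\|_{Y_{\sigma-\delta}}\le\delta^{-1}\|f\|_{Y_\sigma}$. Expanding $e^{ij\alpha}$ gives
\begin{equation}\label{comp}
\|f(\vp,s+\alpha(\vp,s))\|_{Y_\sigma}\le\|f\|_{Y_{\sigma+\eta}}\qquad\text{if }\|\alpha\|_{Y_\sigma}\le\eta .
\end{equation}
If $\sigma\ge1$ and a real $\alpha$ is small in $X_\sigma$, the contraction principle and \eqref{comp} show that the inverse of $s\mapsto s+\alpha$ differs from the identity by a small element of $Y_{\sigma-1/2}$.

We denote by $\langle f\rangle$ the mean of $f$, by $\Lambda$ the multiplier $|j|$, and by $P_{>0}$, $P_{<0}$, $P_{\le0}$ the projections on $j>0$, $j<0$, $j\le0$. We let $\Lambda^{-1}$ vanish on $j=0$. The words \emph{even} and \emph{odd} refer to $(\vp,s)\mapsto(-\vp,-s)$, and are applied to real functions of period $2\pi/m$ in $s$. We call $z$ \emph{admissible} if $e^{-is}z$ has real Fourier coefficients and period $2\pi/m$ in $s$. For $0\le\sigma\le8$ set
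\[
\cO_\sigma=\{z\text{ admissible}:\|z-e^{is}\|_{X_\sigma}<e^{-10}\}.
\]

\begin{lemma}\label{kernel}
If $z\in\cO_\sigma$, then each $z(\vp,\cdot)$ is a positively oriented Jordan curve and
\[
\cK[z]=-\tfrac12\Lambda^{-1}+\cR[z].
\]
The map $\cR$ is analytic from $\cO_\sigma$ to the bounded operators from $Y_0$ to $Y_\sigma$, and each of its derivatives is bounded. In particular $F:\cO_\sigma\times\R\to Y_\sigma$ is analytic. Moreover, $iF$ is admissible.
\end{lemma}

\begin{proof}
With $w=e^{is}$ and $w'=e^{is'}$, write $z(\vp,s)-z(\vp,s')=(w-w')(1+Q)$. The quotient $(w^j-w'^j)/(w-w')$ is a sum of $|j|$ monomials $\pm w^kw'^l$ with $|k|+|l|\le|j|+1$. Hence $Q$ has norm at most $e^\sigma\|z-w\|_{X_\sigma}<e^{-2}$ in the Wiener algebra in $(\vp,s,s')$ with weight $e^{\sigma(|k|+|l|)}$. So $\Rea\log(1+Q)$ is a convergent power series in that algebra. This is the kernel of $\cR[z]$, while $\log|w-w'|$ gives $-\frac12\Lambda^{-1}$. The kernel of $\cK[z]$ is unchanged when $(\vp,s,s')$ changes sign, and when $s$ and $s'$ are both shifted by $2\pi/m$. This gives the last assertion.
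\end{proof}

\subsection{The linearized operator}

Write $x\times y=\Ima(\bar xy)$ and $\nn=-i/\bar z_s$. Every $h$ decomposes as
\[
h=az_s+b\nn,\qquad a=\Rea(h/z_s),\qquad b=h\times z_s .
\]
We call $a$ and $b$ the tangential and normal coordinates of $h$. If $h$ is admissible, then $a$ is odd and $b$ is even. If $ih$ is admissible, the parities are reversed. Let $\tau_1,\tau_2$ be the coordinates of $iz$, and let $\cT b$ be the tangential coordinate of
\[
b\,(\cD\nn+i\Omega\nn)+D_z\big(\cK[z]z_s\big)(b\nn).
\]
For $z\in\cO_\sigma$, $|\Omega|\le1$ and $0<\delta\le\min(1,\sigma)$, the functions $z_s^{\pm1},\nn,\tau_1,\tau_2$ are bounded in $Y_\sigma$, and Lemma \ref{kernel} gives
\begin{equation}\label{frame}
\|z_s\|_{X_{\sigma-\delta}}+\|\nn\|_{X_{\sigma-\delta}}\le C\delta^{-1},\qquad
\|\cT b\|_{Y_{\sigma-\delta}}\le C\delta^{-1}\|b\|_{X_{\sigma-\delta}} .
\end{equation}
The derivatives of these objects with respect to $(z,\Omega)$ satisfy the same bounds. Finally, put
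\[
M=\cD-\tfrac12\partial_s\Lambda^{-1},\qquad\text{with symbol}\quad i\big(\omega\ell+\mu j-\tfrac12\sgn j\big).
\]

\begin{lemma}\label{triangular}
For $h=az_s+b\nn$ and $\hO\in\R$,
\[
DF(z,\Omega)(h,\hO)=(\cD a+\cT b+\hO\tau_1)\,z_s+(Mb+\partial_s\cR[z]b+\hO\tau_2)\,\nn+Eh,
\]
where $Eh=aF_s-b\,(\nn\times F_s)\,\nn$ and $F=F(z,\Omega)$.
\end{lemma}

\begin{proof}
Let $L=D_zF(z,\Omega)$. The velocity does not depend on the parametrization. Differentiating $F$ along $z(\vp,s+ta)$ therefore gives $L(az_s)=(\cD a)z_s+aF_s$. The tangential coordinate of $L(b\nn)$ is $\cT b$ by definition. It remains to compute $Lh\times z_s$.

Let $v$ be the velocity on the curve and $\Gamma=\cD z+i\Omega z=v+F$. Since $h\times v=h\cdot\nabla\psi$, we have
\[
F\times z_s=\Gamma\times z_s+\partial_s(\psi\circ z).
\]
The outward displacement of the curve times arclength is $b\,ds$. Hence the variation of $\psi\circ z$ is $h\times v+\cK[z]b$, and
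\[
Lh\times z_s+F\times h_s=(\cD h+i\Omega h)\times z_s+\Gamma\times h_s+\partial_s\big(h\times(\Gamma-F)\big)+\partial_s\cK[z]b .
\]
The terms containing $h_s$ cancel, and so do $ih\times z_s$ and $h\times iz_s$. We are left with
\[
Lh\times z_s=\cD b+\partial_s\cK[z]b-h\times F_s .
\]
Take $h=b\nn$ and apply Lemma \ref{kernel}.
\end{proof}

\section{Conformal mapping}

The expansion in the amplitude is much simpler in the exterior conformal parameter $w=e^{i\theta}$. We use the spaces of Section 2 with $\theta$ in place of $s$. Let
\[
\Phi(\vp,\theta)=c(\vp)\,w\,(1+\bar u),\qquad u=\sum_{j\in m\mathbb N}u_j(\vp)w^j,\qquad p=(1-\Lambda)u,
\]
where $\mathbb N=\{1,2,\dots\}$, $c>0$ is even, and $u$ is small and has real Fourier coefficients on $\T^2$.

\subsection{The equation in the conformal parameter}

We start from the Cauchy integral formula for the boundary velocity (see \cite[Section 2]{HHMV}),
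\[
\overline{v(z)}=\frac i2\cdot\frac1{2\pi i}\int_{\partial D}\frac{\bar\zeta-\bar z}{\zeta-z}\,d\zeta .
\]
Regarding $\Phi$ as a function of $w$, we have $\Phi(w')-\Phi(w)=c\,(w'-w)(1+Q)$ with
\[
Q=-\sum_k\bar u_k\sum_{a=1}^{k-1}w'^{-a}w^{a-k}.
\]
Thus $d\zeta/(\zeta-z)=dw'/(w'-w)+d\log(1+Q)$. The first part contributes $-c/w$ to the Cauchy integral. In the second we integrate by parts. The result is
\begin{equation}\label{G}
\bar v=-\frac{ic}{2w}(1+G),\qquad
G=\frac{w}{2\pi i}\int_{|w'|=1}\sum_d(d-1)u_dw'^{\,d-2}\,\log(1+Q)\,dw' .
\end{equation}
As in Lemma \ref{kernel}, $u\mapsto G$ is analytic from a neighborhood of $0$ in $X_\sigma$ to $Y_\sigma$. Also $P_{>0}G=0$. Expanding the logarithm, $G=G_2+G_3+O(u^4)$ with
\[
G_2=P_{\le0}(p\bar u),\qquad
G_3=-\frac12\sum_{k,l,d}(d-1)N_{kld}\,u_d\bar u_k\bar u_l\,w^{d-k-l}.
\]
Here $N_{kld}$ counts the decompositions $d-1=a+a'$ with $1\le a\le k-1$ and $1\le a'\le l-1$. It vanishes unless $d\ge2$ and $j:=k+l-d\ge1$, and then
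\[
N_{kld}=\min(k-1,\,l-1,\,d-2,\,j).
\]

Now let $z=\Phi\circ\chi$, meaning $z(\vp,s)=\Phi(\vp,\chi(\vp,s))$, where $\chi-s$ is odd. Write $\Omega=\frac12+\e^2\nu$ and $\kappa=\omega c_\vp/c$, and let $V(\vp,\theta)$ be any even function. Using $\Phi_\theta=icw(1+\bar p)$ and \eqref{G}, the chain rule gives
\begin{equation}\label{identity}
F(z,\Omega)=\big(icw\,\overline{\cH}\big)\circ\chi+(\Phi_\theta\circ\chi)\big(\cD\chi-V\circ\chi+\e^2\nu\big),
\end{equation}
where
\[
\cH=i\omega u_\vp+\tfrac12u+\e^2\nu\Lambda u+i\kappa(1+u)+V(1+p)-\tfrac12G .
\]

We shall solve $\cH=f$, where the small forcing term $f\in Y_\sigma$ has real Fourier coefficients and period $2\pi/m$ in $\theta$. The frequencies $j\le0$ of this equation read
\begin{equation}\label{neg}
P_{\le0}V+i\kappa+P_{\le0}(Vp)=\tfrac12G+P_{\le0}f .
\end{equation}
Consider the pairs with $V$ even and $\kappa=\kappa(\vp)$ odd. The map $(V,\kappa)\mapsto P_{\le0}V+i\kappa$ is an isomorphism of these pairs onto the functions with real coefficients and frequencies $j\le0$ in $m\Z$. So, for small $u$, equation \eqref{neg} determines $V$ and $\kappa$ in $Y_\sigma$ as analytic functions of $(u,f)$. Since $\kappa$ is odd, we may then define $c=\exp(\omega^{-1}\partial_\vp^{-1}\kappa)$. From now on $V,\kappa,c$ are chosen in this way. What remains of $\cH=f$ is
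\begin{equation}\label{pos}
i\omega u_\vp+\tfrac12u+\e^2\nu\Lambda u+\mathcal N-P_{>0}f=0,\qquad
\mathcal N=P_{>0}\big(V(1+p)\big)+i\kappa u .
\end{equation}

\subsection{The cubic terms}

Set
\[
g=P_{<0}(p\bar u),\qquad W=-\sum_{k,d}\big(\min(k,d)-1\big)u_k\bar u_d\,w^{k-d}.
\]
Then $W$ is real, $P_{\le0}W=G_2$ and $P_{>0}W=\bar g$. Take $f=0$. At second order \eqref{neg} gives $V_2=\frac12W$ and $\kappa_2=0$. At third order it gives $P_{<0}V_3=\frac12G_3-\frac12P_{<0}(Wp)$, whose conjugate is $P_{>0}V_3$. Therefore
\begin{equation}\label{N}
\mathcal N=\tfrac12\bar g+\tfrac12\big[\overline{G_3}+P_{>0}(Wp-W\bar p)\big]+O(u^4).
\end{equation}

\begin{lemma}\label{cubic}
Let $u=U(\theta)$ have real coefficients. For $j\ge1$, the $j$-th Fourier coefficient of $Wp-U(1-\Lambda)g+\overline{G_3}$ is
\[
\frac j2\sum_{k+l=d+j}\big(\min(k,l,d,j)-1\big)U_kU_lU_d .
\]
\end{lemma}

\begin{proof}
Adding the coefficients of the ordered triples $(k,l,d)$ and $(l,k,d)$, we get
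\begin{align*}
&(\min(k,d)-1)(l-1)+(\min(l,d)-1)(k-1)\\
&\qquad+\mathbf 1_{k<d}(k-1)(1+k-d)+\mathbf 1_{l<d}(l-1)(1+l-d)-(d-1)N_{kld}.
\end{align*}
Assume $k\le l$. In the three possible cases this equals
\[
\begin{array}{ll}
d\le k: & (d-1)(k+l-2)-(d-1)(d-2)=(d-1)j,\\[2pt]
k<d\le l: & (k-1)\big[(l-1)+(d-1)+(1+k-d)-(d-1)\big]=(k-1)j,\\[2pt]
l<d: & (k+l-2)j-(d-1)j=(j-1)j.
\end{array}
\]
In each case the value is $j(\min(k,l,d,j)-1)$.
\end{proof}

\section{Bifurcation in the limit system}

For $U=\sum_{j\in m\mathbb N}U_je^{ij\theta}$ with real coefficients, put $V_*=\frac12W(U)-\nu$. We shall see in the next section that, as $\e\to0$, the problem reduces to
\begin{gather}
\Psi_j:=\Big(4\nu-\frac{4\lambda}j\Big)U_j+\sum_{k+l=d+j}\big(\min(k,l,d,j)-1\big)U_kU_lU_d=0,\qquad j\in m\mathbb N,\label{L1}\\
\langle1/V_*\rangle^{-1}=\rho .\label{L2}
\end{gather}
Equation \eqref{L1} describes the traveling waves of the filamentation equation of \cite{CDG} (the case $\sigma=1$ in the notation of that paper). Equation \eqref{L2} prescribes the mean speed of the boundary particles. Since $j\min(k,l,d,j)\le2kl$, the map $\Psi$ is analytic from $X_\sigma$ to $X_\sigma$, with bounds independent of $\sigma$.

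\begin{prop}\label{limit}
There are a closed square $\Xi\subset\R\times(0,\infty)$ and a smooth family $\xi=(\lambda,\rho)\mapsto(U,\nu)\in X_{10}\times\R$ of solutions of \eqref{L1}--\eqref{L2} such that, on $\Xi$:
\begin{enumerate}
\item[(a)] $U$ has the form stated in Theorem B, and $\|V_*/\rho-1\|_{Y_{10}}$ is smaller than any number fixed in advance;
\item[(b)] the derivative of \eqref{L1}--\eqref{L2} with respect to $(U,\nu)$ is invertible on $X_\sigma\times\R$ (functions of the same type as $U$) for all $0\le\sigma\le10$;
\item[(c)] $\lambda/\rho\notin\Z$, \ $\nu-\lambda>0$ \ and \ $\partial_\lambda(\nu-\lambda)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $m=1$, the coefficient $U_1$ does not occur in the cubic sums or in $W$, and $\Psi_1=4(\nu-\lambda)U_1$. We take $U_1=0$. This block is invertible once we know that $\nu\ne\lambda$. So in all cases only $j=n,n+m,\dots$ have to be considered. Put $q=n-1$, $U_n=1$ and $U_{n+m}=B$.

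At $U=e^{in\theta}$ we have $\Psi_n=4\nu-4\lambda/n+q$. The derivative of $(\Psi_j)_{j>n}$ with respect to $(U_j)_{j>n}$ is diagonal there, with entries $4\nu-4\lambda/j+2q$. Both $\Psi_n$ and the entry $j=n+m$ vanish for
\[
\lambda_0=-\frac{qn(n+m)}{4m},\qquad \nu_0=\frac{\lambda_0}n-\frac q4 .
\]
At these values the other entries are $4\lambda_0\big(\frac1{n+m}-\frac1j\big)$. They are bounded away from zero, and the one for $j=n+2m$ is $-qn/(n+2m)$.

By the implicit function theorem, the equations with $j\ge n+2m$ determine the corresponding $U_j$ as analytic functions of $(B,\lambda,\nu)$ near $(0,\lambda_0,\nu_0)$. They vanish for $B=0$. The only source term of order $B^2$ is $qB^2$, in $\Psi_{n+2m}$. Thus
\[
U_{n+2m}=-\frac{qB^2}{4\nu-4\lambda/(n+2m)+2q}+O(B^3),
\]
and the rest of the series is $O(B^3)$. The two remaining equations $\Psi_n=0$ and $\Psi_{n+m}/B=0$ are
\begin{gather*}
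4\nu-\frac{4\lambda}n+q+2qB^2+O(B^3)=0,\\
4\nu-\frac{4\lambda}{n+m}+2q+(q+m)B^2+2qU_{n+2m}+O(B^3)=0 .
\end{gather*}
Their Jacobian in $(\lambda,\nu)$ is non-zero at $B=0$. We obtain an analytic curve of solutions on which $U_{n+2m}=(1+2m/n)B^2+O(B^3)$ and, up to errors $O(B^3)$,
\[
\lambda=\lambda_0(1+c_1B^2),\qquad c_1=1+\frac mq+\frac{4m}n,\qquad
\nu=\frac\lambda n-\frac q4(1+2B^2).
\]

On this curve
\[
V_*=-\nu-\frac q2-\frac{q+m}2B^2-qB\cos m\theta-qU_{n+2m}\cos2m\theta+O(B^3).
\]
At $B=0$ this is the constant $\rho_0=qn/(4m)$. The harmonic mean of $V_*$ is $\langle V_*\rangle-q^2B^2/(2\rho_0)+O(B^3)$. Hence, again up to $O(B^3)$,
\begin{gather*}
\rho=-\frac\lambda n-\frac q4-\Big(\frac m2+\frac{2qm}n\Big)B^2=\rho_0(1+c_2B^2),\qquad
c_2=c_1-\frac mn\Big(\frac mq+\frac{4m}n-1\Big),\\
\nu-\lambda=\frac q4(K-1)(1+c_3B^2),\qquad K=\frac{q(n+m)}m,\qquad c_3=c_1+\frac{c_1-2}{K-1}.
\end{gather*}
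Since $4m/n\ge2$ and $K\ge2$, we have
\begin{equation}\label{twist}
c_2<c_1<c_3 .
\end{equation}

The system is invariant under $(U,\lambda,\nu,\rho)\mapsto(AU,A^2\lambda,A^2\nu,A^2\rho)$. This gives a family with two parameters $(A,B)$. Fix a small $B_*>0$. By \eqref{twist}, both $\lambda/\rho$ and $(\nu-\lambda)/\rho$ have non-zero derivative in $B$ at $B_*$. So $(A,B)\mapsto(\lambda,\rho)$ is a local diffeomorphism at $(1,B_*)$, and $\partial_\lambda(\nu-\lambda)\ne0$ there. Moreover, $\lambda/\rho$ is close to the integer $\lambda_0/\rho_0=-(n+m)$ and different from it. Taking for $\Xi$ a small square centered at the image of $(1,B_*)$, we get (a) and (c).

For (b), the two steps above show that, when $B\ne0$, the derivative of $\Psi$ with respect to $\big(\lambda,\nu,(U_j)_{j\ne n,n+m}\big)$ is invertible. The smallness required of $B$ is uniform in $\sigma\in[0,10]$. Thus the derivative of $\Psi$ with respect to $(U,\lambda,\nu)$ is onto, and its kernel is the tangent plane to our family. On that plane the variations of $\lambda$ and of $\langle1/V_*\rangle^{-1}$ can be prescribed in exactly one way. This is (b).
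\end{proof}

Let $\chi_*(s)=s+\alpha_*(s)$ be the inverse of $\theta\mapsto\rho\int_0^\theta d\theta'/V_*$. By \eqref{L2}, $\alpha_*$ is odd and periodic, and
\begin{equation}\label{chi}
\rho\,\chi_*'=V_*\circ\chi_* .
\end{equation}
By (a), we may and do fix $\Xi$ so that $\alpha_*$ is very small in $X_9$. In particular $\|e^{i\chi_*}-e^{is}\|_{X_8}<\frac12e^{-10}$.

\section{Approximate solutions}

We now construct an approximate solution of \eqref{F}. By carrying a forcing term along, we obtain at the same time an approximate inverse of the linearized operator.

\begin{prop}\label{approx}
For small $\e>0$ and $\xi\in\Xi$ there are $z_0\in\cO_8$, a number $\Omega_0=\frac12+\e^2\nu(\xi)+O(\e^3)$, and a linear map $T$ with the following property. If $f\in Y_7$ and $if$ is admissible, then $Tf\in X_4\times\R$ has an admissible first component, and
\begin{gather*}
\|F(z_0,\Omega_0)\|_{Y_8}\le C\e^{60},\qquad \|Tf\|_{X_4\times\R}\le C\e^{-4}\|f\|_{Y_7},\\
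\|DF(z_0,\Omega_0)Tf-f\|_{Y_4}\le C\e^{56}\|f\|_{Y_7}.
\end{gather*}
These estimates, and the one for $\Omega_0$, remain true after one differentiation in $\xi$. Also $\partial_\xi z_0$ is bounded in $X_8$. Finally, $z_0=\Phi\circ\chi$ with $\chi=\chi_*+O(\e)$ and $\Phi=e^{i\theta}(1+\e e^{-i\vp}\overline{U(\xi)})+O(\e^2)$ in $X_8$.
\end{prop}

\begin{proof}
\emph{Rescaling.} In Section 3 replace $f$ by $\e^4f$ and write
\[
u=\e e^{i\vp}U(\theta)+\e^2y(\vp,\theta),\qquad \chi=s+\alpha(s)+\e^2\beta(\vp,s).
\]
Here $y=\sum_{\ell\ne1}y_\ell(\theta)e^{i\ell\vp}$, the functions $\alpha$ and $\beta$ are odd, and $\beta$ has zero mean in $\vp$. The unknown is $\xx=(U,\nu,y,\alpha,\beta)$. Write the left-hand side of \eqref{pos} as $\e^3e^{i\vp}\cF_1+\e^2\cF_2$, where $\cF_1$ is independent of $\vp$ and $\cF_2$ has no $e^{i\vp}$ component. Put
\[
\cF_3=\e^{-2}(\cD\chi-V\circ\chi)+\nu .
\]
The quadratic term $\bar g(e^{i\vp}U)$ in \eqref{N} is independent of $\vp$. Hence $\cF=(\cF_1,\cF_2,\cF_3)$ has no pole at $\e=0$. There it does not depend on $f$, and by \eqref{N} it equals
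\begin{align*}
\cF_1&=(\nu\Lambda-\lambda)U+\tfrac12P_{>0}\big[\bar p\,y_2+U(1-\Lambda)\bar y_0+\overline{G_3}+Wp\big],\\
\cF_2&=\tfrac12(i\partial_\vp+1)y+\tfrac12\bar g,\\
\cF_3&=\rho(1+\alpha')+\tfrac12\beta_\vp-V_*(s+\alpha),
\end{align*}
with $p,g,W,G_3$ computed from $U$. The equation $\cF_2=0$ gives $y=-\bar g$. Then, by Lemma \ref{cubic}, the $j$-th coefficient of $\cF_1$ is $j\Psi_j/4$. So Proposition \ref{limit} and \eqref{chi} provide a zero $\xx_0=(U,\nu,-\bar g,\alpha_*,0)$ of $\cF$ at $\e=0$.

For $5\le\sigma\le10$, we measure $(U,y)$ in $X_\sigma$ and $(\alpha,\beta)$ in $X_{\sigma-1}$. We measure $(f,\cF_1,\cF_2)$ in $Y_\sigma$ and $\cF_3$ in $Y_{\sigma-1}$. By Section 3 and \eqref{comp}, $\cF$ is then analytic in $(\e,\xx,f)$ near $(0,\xx_0,0)$.

\emph{The linearized system at $\e=0$.} We claim that $\mathcal L=D_\xx\cF(0,\xx_0)$ is invertible, with an arbitrarily small loss in $\sigma$. Consider $\mathcal L\dot\xx=(r_1,r_2,r_3)$, a dot denoting a variation. The symbol $1-\ell$ of $i\partial_\vp+1$ does not vanish for $\ell\ne1$. So the second equation gives $\dot y$ in terms of $\dot U$ and $r_2$, with a gain of one derivative in $\vp$. The first equation then becomes the linearization of \eqref{L1}, with a known right-hand side.

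The part of the third equation with zero mean in $\vp$ gives $\dot\beta$. In its mean in $\vp$ put $\dot\alpha=\chi_*'\,\zeta$. By \eqref{chi} we obtain
\[
\rho\,\chi_*'\,\zeta'=\dot V_*\circ\chi_*+\frac1{2\pi}\int_\T r_3\,d\vp .
\]
This has a unique odd periodic solution $\zeta$ if and only if
\[
\rho^2\langle\dot V_*/V_*^2\rangle=-\langle r_3/\chi_*'\rangle,
\]
which is the linearization of \eqref{L2}. The claim follows from Proposition \ref{limit}(b). Note that $r_3$ enters the equations for $(\dot U,\dot\nu,\dot y)$ only through a scalar, so that its smaller strip causes no loss.

\emph{Expansion.} Put $\xx(\e,f)=\sum_{k=0}^{60}\e^k\xx_k(f)$. For $k\ge1$, the coefficient of $\e^k$ in $\cF(\e,\xx(\e,f),f)$ is $\mathcal L\xx_k$ plus a polynomial in $f,\xx_1,\dots,\xx_{k-1}$. We choose $\xx_1,\dots,\xx_{60}$ successively so that these coefficients vanish, losing less than $1/2$ in $\sigma$ altogether. The $\xx_k$ are polynomials in $f$ and are smooth in $\xi$. By Taylor's formula, $\cF(\e,\xx(\e,f),f)$ and its derivatives in $f$ and $\xi$ at $f=0$ are $O(\e^{61})$.

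The corresponding $z(f)=\Phi\circ\chi$ belongs to $X_{\sigma-2}$. By \eqref{identity},
\begin{equation}\label{forced}
F(z(f),\Omega(f))=\e^4\big(icw\bar f\big)\circ\chi+O(\e^{61})\qquad\text{in }Y_{\sigma-2},
\end{equation}
and this relation may be differentiated in $f$ and $\xi$ at $f=0$. Taking $f=0$ and $\sigma=10$ we obtain $z_0$ and $\Omega_0$.

Now take $\sigma=6$. Let $\tilde f\in Y_7$ with $i\tilde f$ admissible. Define $f$ by $(icw\bar f)\circ\chi=\tilde f$, where $c$ and $\chi$ are those of $z_0$. Then $f$ has the required symmetries, and $\|f\|_{Y_6}\le C\|\tilde f\|_{Y_7}$ by \eqref{comp}. Set
\[
T\tilde f=\e^{-4}\frac d{dt}\Big|_{t=0}\big(z(tf),\Omega(tf)\big).
\]
Differentiating \eqref{forced} gives the estimates for $T$.
\end{proof}

\section{Inversion of the linearized operator}

Let $\Xi_\e$ be the set of those $\xi\in\Xi$ for which
\begin{equation}\label{dioph}
\Big|\omega\ell+\mu j-\frac e2\Big|\ge\frac{\e^3}{j^2}\qquad
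\text{for all }\ell\in\Z,\ j\ne0,\ e\in\{0,\sgn j\}.
\end{equation}
From here until the end of Subsection 7.1, every function depends on $\xi\in\Xi_\e$, and \emph{each norm stands for its supremum over $\Xi_\e$ plus its Lipschitz constant in $\xi$}. The algebra property, the bounds of Section 2 and the estimates of Proposition \ref{approx} all hold in these norms.

Let $d=d_{\ell j}(\xi)$ be the symbol of $\cD$ or of $M$, with $(\ell,j)\ne(0,0)$. If $j=0$ or $|\ell|\ge6(1+|j|)$, then $|d|\ge|\ell|/6$. Using \eqref{dioph} in the other cases, we get
\[
\frac{1+|\ell|}{|d|}\le C\e^{-3}(1+|j|)^3 .
\]
Since $|d(\xi)-d(\xi')|\le\e^2(|\ell|+|j|)|\xi-\xi'|$, the Lipschitz constant of $(1+|\ell|)/d$ is at most $C\e^{-4}(1+|j|)^7$. Therefore, if $\langle f\rangle=0$ and $0<\delta\le1$,
\begin{equation}\label{small}
\|\cD^{-1}f\|_{X_{\sigma-\delta}}+\|M^{-1}f\|_{X_{\sigma-\delta}}\le C\e^{-4}\delta^{-8}\|f\|_{Y_\sigma}.
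\end{equation}
The essential point is that nothing is lost in the variable $\vp$.

\begin{prop}\label{inverse}
Let $1\le\sigma-\delta<\sigma\le2$, and let $z$ be admissible with
\[
\|z-z_0\|_{X_\sigma}+|\Omega-\Omega_0|\le\e^{20}.
\]
For $\e$ small, independently of $\sigma$ and $\delta$, the following holds. For each $f\in Y_\sigma$ with $if$ admissible there are an admissible $h$ and a real $\hO$ such that
\[
DF(z,\Omega)(h,\hO)=f+Eh,\qquad
\|h\|_{X_{\sigma-\delta}}+|\hO|\le C\e^{-16}\delta^{-20}\|f\|_{Y_\sigma}.
\]
\end{prop}

\begin{proof}
In view of Lemma \ref{triangular}, consider the operator
\[
\cA(b,\hO)=\big(Mb+\partial_s\cR[z]b+\hO\tau_2,\ \langle\cT b+\hO\tau_1\rangle\big).
\]
It sends an even function and a real number to an odd function and a real number. Let $\cA_0$ be this operator at $(z_0,\Omega_0)$. The subscript $0$ has the same meaning for $\cT$, $\nn$ and $E$.

\emph{Step 1: smooth data.} Given an odd $f_2\in Y_7$ and $t\in\R$, let
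\[
(h,\hO)=T(t\,\partial_sz_0+f_2\nn_0),\qquad S(f_2,t)=(h\times\partial_sz_0,\hO).
\]
Then $S:Y_7\times\R\to X_3\times\R$ has norm $O(\e^{-4})$. By Proposition \ref{approx}, $E_0h$ is $O(\e^{56})$ in $Y_4$ for data of norm one. In the formula of Lemma \ref{triangular} take the normal coordinate, and the mean of the tangential coordinate. Since $\langle\cD a\rangle=0$, we get
\[
\|\cA_0S-I\|_{Y_7\times\R\to Y_3\times\R}\le C\e^{56}.
\]

\emph{Step 2: rough data.} Let $\mathcal Z$ be the space of pairs $(f_2,t)$ with $f_2\in Y_{1/2}$ odd and $t$ real. Put $\cB_0(f_2,t)=(M^{-1}f_2,0)$. Then $\cA_0\cB_0=I+\mathcal J$, where
\[
\mathcal J(f_2,t)=\big(\partial_s\cR[z_0]M^{-1}f_2,\ \langle\cT_0M^{-1}f_2\rangle-t\big).
\]
By \eqref{small}, \eqref{frame} and Lemma \ref{kernel} with $\sigma=8$, the operator $\mathcal J$ maps $\mathcal Z$ to $Y_7\times\R$ with norm $O(\e^{-4})$. So Step 1 applies to its range. The operator
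\[
\cB=\cB_0-S\mathcal J:\mathcal Z\to X_{1/4}\times\R
\]
has norm $O(\e^{-8})$, and on $\mathcal Z$
\[
\cA_0\cB=I-(\cA_0S-I)\mathcal J=I+O(\e^{52}).
\]
The multiplier $M$ does not depend on $(z,\Omega)$. Hence, by Lemma \ref{kernel} and the bounds for the derivatives in \eqref{frame}, $\cA-\cA_0$ maps $X_{1/4}\times\R$ to $\mathcal Z$ with norm $O(\e^{20})$. Thus $\cA\cB=I+O(\e^{12})$. Consequently $\cB(\cA\cB)^{-1}$ is an exact right inverse of $\cA$, of norm $O(\e^{-8})$.

\emph{Step 3: regularity.} Write $f=f_1z_s+f_2\nn$ and assume $\|f\|_{Y_\sigma}=1$. By Step 2 there is a solution of $\cA(b,\hO)=(f_2,\langle f_1\rangle)$ with $\|b\|_{X_{1/4}}+|\hO|\le C\e^{-8}$. It satisfies
\[
b-\langle b\rangle=M^{-1}\big(f_2-\partial_s\cR[z]b-\hO\tau_2\big).
\]
By Lemma \ref{kernel}, the bracket is $O(\e^{-8}\delta^{-1})$ in $Y_{\sigma-\delta/4}$. So $\|b\|_{X_{\sigma-\delta/2}}\le C\e^{-12}\delta^{-9}$ by \eqref{small}. The even function $f_1-\cT b-\hO\tau_1$ has zero mean, and we set
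\[
a=\cD^{-1}(f_1-\cT b-\hO\tau_1).
\]
By \eqref{frame} and \eqref{small}, $\|a\|_{X_{\sigma-\delta}}\le C\e^{-16}\delta^{-18}$. Now $h=az_s+b\nn$ has the desired properties, by Lemma \ref{triangular} and \eqref{frame}.
\end{proof}

\section{Proof of Theorem B}

\subsection{The iteration}

Put $\sigma_k=1+2^{-k}$ and $\delta_k=2^{-k-1}$. Given $(z_k,\Omega_k)$, let $e_k=\|F(z_k,\Omega_k)\|_{Y_{\sigma_k}}$. Apply Proposition \ref{inverse} with $f=-F(z_k,\Omega_k)$ to obtain $(h_k,\hO_k)$, and set
\[
(z_{k+1},\Omega_{k+1})=(z_k+h_k,\Omega_k+\hO_k).
\]
The new error is $Eh_k$ plus a Taylor remainder quadratic in $(h_k,\hO_k)$. Since
\[
\|Eh_k\|_{Y_{\sigma_{k+1}}}\le C\delta_k^{-1}e_k\|h_k\|_{X_{\sigma_{k+1}}},
\]
we get
\[
e_{k+1}\le C_1\e^{-32}\delta_k^{-40}e_k^2 .
\]
Thus $t_k=C_1\e^{-32}2^{40(k+2)}e_k$ satisfies $t_{k+1}\le t_k^2$, and $t_0=O(\e^{28})$. The $k$-th correction has norm at most $C\e^{16}t_k$. The corrections therefore add up to $O(\e^{44})$, so the hypothesis of Proposition \ref{inverse} holds at every step. In the limit we obtain, for all $\xi\in\Xi_\e$, a solution of $F(z,\Omega)=0$ with
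\begin{equation}\label{close}
\|z-z_0\|_{X_1}+|\Omega-\Omega_0|\le C\e^{44}.
\end{equation}
This bound includes the Lipschitz constants in $\xi$.

The function $z$ is $C^1$ on $\T^2$, real analytic in $s$, and admissible. So it defines an $m$-fold symmetric patch solution with analytic boundary. Formula \eqref{shape} follows from \eqref{close} and the last assertion of Proposition \ref{approx}. Since $\arg Z(t,s)-(\Omega+\mu)t$ is bounded in $t$, the boundary particles have mean angular velocity $\Omega+\e^2\rho$.

\subsection{The measure of the good set}

Fix $\lambda$, $j\ne0$ and $e$. As $\rho$ varies, at most $C(1+\e^2|j|)$ values of $\ell$ can violate \eqref{dioph}. Each of them excludes an interval of values of $\rho$ of length at most $2\e|j|^{-3}$. Summing over $j$ and integrating in $\lambda$ gives $|\Xi\setminus\Xi_\e|\le C\e$. This completes the proof of assertion 1.

\subsection{The geometry of the motion}

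Let $r_j(t)$ be the $j$-th Fourier coefficient of the polar radius of $D_t$. By \eqref{shape},
\[
r_j(t)=\frac\e2\,U_j\,e^{i(\omega-j\Omega)t}+O(\e^2),\qquad j\ge1 .
\]
Since $U_1=0$, the centroid of $D_t$ is $O(\e^2)$. So this expansion is also valid with the centroid as pole. With that choice of pole, the quantity
\begin{equation}\label{inv}
r_{n+m}^{\,n}\,\bar r_n^{\,n+m}=\Big(\frac\e2\Big)^{2n+m}U_{n+m}^{\,n}U_n^{\,n+m}\big(e^{-im\omega t}+O(\e)\big)
\end{equation}
is unchanged by rigid motions of the domain. It is not constant in time, so the patch does not move rigidly.

If $\Omega/\omega$ is rational, then $D_t$ is clearly periodic. Conversely, take the origin as pole. Then $r_j(t)$ is $e^{-ij\Omega t}$ times a periodic function of $\omega t$, whose first harmonic is non-zero for $j=n$ and $j=n+m$. If $D_t$ is periodic, the frequencies $\omega-n\Omega$ and $\omega-(n+m)\Omega$ must therefore be integer multiples of a common number. So $\Omega/\omega$ is rational. This proves assertion 2.

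\subsection{Prescribing the ratio of the frequencies}

On $\Xi_\e$ define $\Theta_\e=\e^{-2}(\Omega/\omega-1)$. By \eqref{close} and Proposition \ref{approx},
\[
\Theta_\e=2(\nu(\xi)-\lambda)+O(\e)
\]
in the Lipschitz norm. Extend the error term to $\Xi$ with the same bound. Let $(\lambda_*,\rho_*)$ be the center of $\Xi$, and let $\Theta_*>0$ be the value of $2(\nu-\lambda)$ there. By Proposition \ref{limit}(c), for small $\e$ the function $\Theta_\e$ is strictly monotone in $\lambda$, with slope bounded away from zero. Hence the level set $\Theta_\e=\Theta_*$ contains a graph $\lambda=\lambda_\e(\rho)$, $\rho\in J$. The interval $J\ni\rho_*$ and a bound for the Lipschitz constant of $\lambda_\e$ can be taken independent of $\e$.

We claim that the graph lies in $\Xi_\e$, except for a set of values of $\rho$ of measure $O(\e)$. Along the graph, the difference quotients of $\mu/\omega$ with respect to $\rho$ lie between $\e^2$ and $3\e^2$, while those of $1/\omega$ are $O(\e^2)$. So there is $j_0$, independent of $\e$, such that for $|j|\ge j_0$ the function
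\[
\rho\mapsto\frac{\mu j-e/2}{\omega}
\]
is monotone, with difference quotients of absolute value between $\e^2|j|/2$ and $4\e^2|j|$. The count in Subsection 7.2 shows that these $j$ exclude a set of measure $O(\e)$.

Now let $0<|j|<j_0$. If $\ell\ne e$, the left-hand side of \eqref{dioph} is at least $1/4$. If $\ell=e$, it equals $\e^2|e\lambda+j\rho|$. This is at least a fixed positive multiple of $\e^2$, because $\rho>0$ and $\lambda/\rho\notin\Z$ on the compact set $\Xi$. So these $j$ exclude nothing, and the claim is proved.

Given $\gamma>1$ close to $1$, choose $\e=\sqrt{(\gamma-1)/\Theta_*}$. Then $\Omega/\omega=\gamma$ for a set of values of $\rho$ of positive measure. Different values of $\rho$ give different solutions, even up to rigid motions, dilations and time shifts. Indeed, $\omega$ is recovered from the mean rate at which \eqref{inv} winds around the origin. Then $\Omega=\gamma\omega$, and $\rho$ is recovered from the mean angular velocity of the boundary particles. This proves assertion 3, and Theorem B follows. \qed

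\section{Conclusion}

We have shown that the complete resonance of the Rankine vortex does not prevent non-rigid recurrent motions from issuing from it. Their frequencies are tuned by the amplitudes alone, through the inequalities \eqref{twist}. The ratio $\Omega/\omega$ is not subject to any arithmetic condition, and this is what produces exactly periodic patches. The small divisors \eqref{dioph} involve instead the speed of the particles along the boundary.

The restriction to two frequencies is used in an essential way. With more than one angle $\vp$, estimate \eqref{small} would lose regularity in $\vp$. The operator $\cR$ does not restore it, so Step 2 of Proposition \ref{inverse} would fail. We do not know whether tori of higher dimension issue from the disc in the scaling of Theorem B, and we make no claim about the stability of the solutions found here.

\end{document}
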